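\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bd}{\partial}
\newcommand{\x}{\times}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Pin}{P_{\mathrm{in}}}
\newcommand{\Pmid}{P_{\mathrm{mid}}}
\newcommand{\Pout}{P_{\mathrm{out}}}

\begin{document}

\title{Every manifold is a leaf: Realization theorem}
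\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected smooth manifold is diffeomorphic to a leaf of
a $C^\infty$ foliation of a closed manifold. In fact, for each $n$ a single
foliation of a closed manifold of dimension $4n+4$ has all connected
$n$-manifolds among its leaves. This answers Sondow's question of 1975 when
the codimension is not prescribed. The leaves lie in an explicit solenoid
with a smooth finite dimensional transversal structure.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $W$ be a closed manifold with a smooth foliation. Each leaf is a
connected manifold, in general non-compact. Since $W$ is covered by finitely
many flow-boxes, a leaf is assembled from finitely many kinds of pieces, and
the rule for assembling them is given by finitely many local diffeomorphisms
of a transversal. One may expect this to restrict the topology of the leaves.
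In 1975 J.~Sondow \cite{So} asked which manifolds occur as leaves.

\medskip

Most of what is known concerns codimension one. In 1985 \'E.~Ghys \cite{Gh}
found, in every dimension $n\geq 3$, manifolds that are not homeomorphic to a
leaf of any codimension one foliation of a closed manifold. Examples were
obtained independently by T.~Inaba, T.~Nishimori, M.~Takamura and N.~Tsuchiya
\cite{INTT}. By contrast, J.~Cantwell and L.~Conlon \cite{CC} proved that every
surface is a leaf in codimension one. Later O.~Attie and S.~Hurder \cite{AH}
gave simply connected non-leaves, and C.~Meni\~no Cot\'on and P.~Schweitzer
\cite{MS} gave exotic $4$-dimensional ones, again in codimension one. In
arbitrary codimension there are obstructions on the quasi-isometry type of a
leaf \cite{AH}, but they concern a given metric and not the underlying
manifold.

\medskip

The closest positive result is due to J.~A.~\'Alvarez L\'opez and R.~Barral
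Lij\'o \cite{AB}. They proved that every connected complete Riemannian
manifold of bounded geometry is a leaf of a compact foliated \emph{space}. By
a theorem of Greene \cite{Gr}, this covers all diffeomorphism types. Their
space is not a manifold, and its holonomy is only continuous. To our
knowledge, it has remained open whether there is a manifold that is not a leaf
of a foliation of a closed manifold in any codimension. We show that there is
none. Throughout, manifolds are $C^\infty$, Hausdorff and second countable,
and have no boundary unless we say so.

\begin{theorem}\textbf{\em (Realization Theorem)}\label{thm:main}
For every $n\geq 1$ there is a closed connected manifold $W$ of dimension
$4n+4$, with a $C^\infty$ foliation of dimension $n$, such that every
connected $n$-manifold is diffeomorphic to a leaf without holonomy.
\end{theorem}

The foliation depends only on $n$. Thus all the non-leaves above become leaves
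in codimension $3n+4$. Since every countable group is the fundamental group of
a $4$-manifold, the case $n=4$ gives the following.

\begin{corollary}
There is a $C^\infty$ foliation of a closed $20$-manifold such that every
exotic $\RR^4$ is a leaf, and every countable group is the fundamental group
of a leaf.
\end{corollary}

Our starting point is the construction by which V.~Mu\~noz and R.~P\'erez
Marco \cite{MPM} realize real homology classes. They take finitely many
blocks, multiply each by a piece of a Cantor set, and glue the products along
spheres by means of one diffeomorphism of a transversal manifold. The
itinerary of a point dictates which blocks appear in its leaf, and the
resulting solenoid comes inside an open foliated manifold. They use a Denjoy
diffeomorphism, in order to prescribe the frequencies of the blocks. We use a
horseshoe, in order to prescribe the blocks one by one.

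Gluing finitely many kinds of blocks along spheres produces only connected
sums with finitely many kinds of summands. So we use the construction to carry
information, and we create the topology in a second step. Our blocks are
cylinders and labelled discs. They form a long finger at each point of
$\NN^m$ in a leaf modelled on $\RR^m$. The fingers do not change the topology
of the leaf, and the labels at their tips can be prescribed at will (section
\ref{sec:colourings}). Now any $n$-manifold can be embedded in $\RR^m$ so that
it is made of translates of finitely many tiles (see the Appendix), and we
take the tiles as labels. In a fibre product of $n+1$ shifted copies of the
construction, every point of the manifold lies over the tip of some finger.
The label of that tip supplies local equations for the manifold, and these
equations cut out a foliation (section \ref{sec:manifolds}). Finally,
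Thurston's existence theorem \cite{Th} makes the ambient manifold closed.

Two devices in section \ref{sec:colourings} are borrowed from the theory of
computation. One is the use of a horseshoe as a tape, as in Moore \cite{Mo}.
The other is the coding of several counters by one product of prime powers, as
in Minsky \cite{Mi}.

\bigskip

{\bf The least codimension.}

\bigskip

Let $q(n)$ be the least $q$ such that every connected $n$-manifold is a leaf
of a $C^\infty$ foliation of codimension $q$ of some closed manifold. We have
$q(2)=1$ by \cite{CC}. For $n\geq 3$, Ghys' examples and theorem
\ref{thm:main} give
 $$
 2\leq q(n)\leq 3n+4\, .
 $$
Our method uses a separate transversal factor for each of the $n+1$ copies,
and it leaves the following open.

\begin{question}
Is $q(n)$ bounded as $n\to\infty$?
\end{question}

\section{Solenoids and foliated manifolds}\label{sec:solenoids}

We collect here the general facts that we use. All foliations are of class
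$C^\infty$.

\begin{definition}
A solenoid in a foliated manifold $X$ is a compact subset of $X$ which is a
union of leaves. The manifold $X$ need not be compact.
\end{definition}

Let $E$ be a foliated manifold. Suppose that a subset $X\subset E$ is, near
each of its points, the zero set of a smooth map to $\RR^c$ whose restriction
to the leaves is a submersion. We say that $X$ is \emph{cut out transversally}.
By the implicit function theorem, $X$ is a submanifold, and its intersections
with the leaves of $E$ define a foliation of $X$ of the same codimension. A
local transversal in $X$ is a local transversal in $E$, and a leafwise loop in
$X$ has the same holonomy in both.

We also need the stability of regular zero sets, in a non-compact form.

\begin{lemma}\label{lem:stability}
Let $M$ be a Riemannian manifold, let $0$ be a regular value of a smooth map
$G:M\to\RR^c$, and let $M_0$ be a closed neighbourhood of $Z=G^{-1}(0)$. There
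is a continuous function $\epsilon:M\to(0,\infty)$ with the following property.
If a smooth map $G':M\to\RR^c$ has no zeros outside $M_0$, and
$|G'-G|+\|dG'-dG\|<\epsilon$ on $M_0$, then the zero set of $G'$ is a
submanifold diffeomorphic to $Z$.
\end{lemma}

\begin{proof}
A tubular retraction onto $Z$, together with $G$, identifies a neighbourhood
of $Z$ with a neighbourhood of $Z\x\{0\}$ in $Z\x\RR^c$. Choose in it a tube
$\{(z,u)\,;\,|u|\leq\delta(z)\}$, with $\delta$ positive and smooth, which is
closed in $M$ and contained in $M_0$. If $\epsilon$ is small enough, then $G'$
has no zeros outside the tube, and for each $z$ the map $u\mapsto u-G'(z,u)$
is a $\frac12$-contraction of the disc $|u|\leq\delta(z)$ into its interior.
So the zero set of $G'$ is the graph of a smooth function on $Z$.
\end{proof}

Recall that a Haefliger structure of codimension $q$ on a manifold $W$ is
given by local smooth maps to $\RR^q$, related by a cocycle of germs of
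diffeomorphisms of $\RR^q$. It has a normal bundle $\nu$ and a differential
$TW\to\nu$, and it is a foliation wherever the differential is surjective. The
pull-back of a foliation by any smooth map is a Haefliger structure. We use
the relative form of the main theorem of \cite{Th} (see also \cite{Me}).

\begin{theorem}\textbf{\em (Thurston)}\label{thm:thurston}
Let $W$ be a closed manifold, let $\cH$ be a $C^\infty$ Haefliger structure on
$W$ of codimension $q\geq2$ with normal bundle $\nu$, and let
$\omega:TW\to\nu$ be a surjective bundle map. Suppose that $\omega$ is the
differential of $\cH$ on a neighbourhood of a compact set $C$. Then $W$ has a
$C^\infty$ foliation of codimension $q$ that coincides with $\cH$ near $C$.
\end{theorem}

\begin{proposition}\label{prop:closing}
Let $X$ be a manifold with a foliation $\cF$ of dimension $n\geq1$ and
codimension $q\geq1$, and let $S\subset X$ be a non-empty solenoid with empty
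interior. There is a closed connected manifold $W$, with a foliation of
dimension $n$ and codimension $q+1$, such that every leaf of $S$ without
holonomy is diffeomorphic to a leaf of $W$ without holonomy.
\end{proposition}

\begin{proof}
We may assume that $X$ is connected. Indeed, we keep only the finitely many
components that meet $S$. To join two of them, take in each a flow-box
disjoint from $S$, and in it a small closed disc of the hyperplane
$\{y_1=0\}$, where $y_1$ is a coordinate along the leaves. Delete the boundary
spheres of the two discs, cut along their interiors, and reglue the two slits
crosswise. This does not affect a neighbourhood of $S$.

Choose a smooth function $f:X\to\RR$ which equals $1$ on an open neighbourhood
$O$ of $S$, has $0$ as a regular value, and is such that $\{f\geq0\}$ is
compact and connected. Then
 $$
 N=\{(x,t)\in X\x\RR\ ;\ t^2=f(x)\}
 $$
is a closed connected hypersurface. Let $\varphi:N\to X$ be the projection.
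The outward unit normal of $N$ for a product metric gives an isomorphism
$TN\oplus\RR\cong\varphi^*TX\oplus\RR$, which is $d\varphi\oplus\mathrm{id}$
over $O\x\{1\}$.

Put $W=N\x S^1$. Foliate $X\x S^1$ by the sets $\ell\x\{s\}$, where $\ell$ is
a leaf of $\cF$, and let $\cH$ be the pull-back of this foliation by
$\varphi\x\mathrm{id}$. The composition
 $$
 TW=TN\oplus\RR\cong\varphi^*TX\oplus\RR\longrightarrow
 \varphi^*(TX/T\cF)\oplus\RR
 $$
is a surjection onto the normal bundle of $\cH$. Over $O\x\{1\}\x S^1$ it is
the differential of $\cH$. By theorem \ref{thm:thurston}, $W$ has a foliation
that coincides with $\cH$ near the compact set $S\x\{1\}\x S^1$. For each leaf
$\ell\subset S$, the set $\ell\x\{1\}\x\{s\}$ is a leaf of this foliation, and
its holonomy is that of $\ell$ times the identity.
\end{proof}

\section{Realization of colourings of $\NN^m$}\label{sec:colourings}

Fix $m\geq2$ and a non-empty finite set $A$. We write
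$\NN=\{0,1,2,\ldots\}$, $\TT^m=\RR^m/\ZZ^m$ and $D=(0,\infty)^m$. A
\emph{colouring} is a map $\kappa:\NN^m\to A$. We construct a foliated
manifold $E$ of codimension $3$ in which every colouring is displayed along
some leaf.

Let $B\subset(0,1)^m$ be a smoothly embedded closed $m$-ball, which we also
regard as a subset of $\TT^m$. Fix a collar $\bd B\x[-1,1]\subset(0,1)^m$,
with coordinates $(u,r)$, which meets $B$ in $\{r\geq0\}$.

\begin{definition}
A collapse is a smooth map $\theta:D\to D$ which is the identity outside the
translates of the collar by the vectors $v\in\NN^m$, and which in the
translate by $v$ has the form $(u,r)\mapsto(u,\gamma_v(r))$, where $\gamma_v$
is non-decreasing and $\gamma_v(r)=r$ for $|r|\geq\frac12$.
\end{definition}

We begin with the transversal. Add a new symbol $\#$ to $A$. Let $g$ be a
$C^\infty$ diffeomorphism of $S^2$ with an invariant Cantor set $\Sigma$ on
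which it is conjugate to the full shift on $A\cup\{\#\}$, that is, a horseshoe
\cite{Sm}. We write the points of $\Sigma$ as sequences $b=(b_i)_{i\in\ZZ}$,
with $(gb)_i=b_{i+1}$. Choose pairwise disjoint open sets
$U_\alpha\subset S^2$, $\alpha\in A\cup\{\#\}$, such that $U_\alpha$ contains
$\{b\in\Sigma\,;\,b_0=\alpha\}$, and put $U=\bigcup_{\alpha\in A}U_\alpha$.
With $\RP^1=\RR\cup\{\infty\}$, define
 $$
 P=\RP^1\x S^2,\qquad h:P\to P,\qquad h(x,b)=(x-1,g(b))\, .
 $$
The map $h$ is a diffeomorphism. Consider the disjoint open subsets
 $$
 \Pin=\RP^1\x U_\#,\qquad
 \Pmid=\{|x|>\tfrac12\}\x U,\qquad
 \Pout=\{|x|<\tfrac12\}\x U,
 $$
where $|\infty|>\frac12$. The manifold $E$ is made of three parts.

\medskip

\emph{The base.} Let $\mathsf p_1,\ldots,\mathsf p_m$ be distinct primes, and
put $N_v=\mathsf p_1^{v_1}\cdots\mathsf p_m^{v_m}$ for $v\in\ZZ^m$. The group
$\ZZ^m$ acts smoothly on $\Pin$ by $v\cdot(x,b)=(N_vx,b)$. Let
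 $$
 E_0=\Big(\big(\RR^m-(\Int B+\ZZ^m)\big)\x\Pin\Big)\big/\,
 (y+v,z)\sim(y,v\cdot z)\, .
 $$
This is a flat bundle over $\TT^m-\Int B$, foliated by the images of the sets
$\{z=\text{const}\}$. Its boundary is $\bd B\x\Pin$.

\medskip

\emph{The cylinders.} Take the open subset
 $$
 \big(P\x(0,1)\big)\ \cup\ \big((\Pin\cup\Pmid)\x\{0\}\big)\ \cup\
 \big(h^{-1}(\Pmid\cup\Pout)\x\{1\}\big)
 $$
of $P\x[0,1]$, and glue $(z,1)$ to $(h(z),0)$ whenever $h(z)\in\Pmid$. The
glued sets are open and closed in the boundary, so the result $Y$ is a
Hausdorff manifold with boundary. Identifying $(z,1)$ with $h(z)$ when
$h(z)\in\Pout$, we have $\bd Y=\Pin\sqcup\Pout$. The interval direction
defines a one-dimensional foliation of $Y$, transverse to the boundary. The
second part is $\bd B\x Y$, foliated by the products of $\bd B$ with the
leaves of $Y$.

\medskip

\emph{The tips.} The third part is $B\x\Pout$, foliated by the discs
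$B\x\{z\}$.

\medskip

We glue the three parts along their boundaries,
 $$
 E=E_0\ \cup_{\bd B\x\Pin}\ (\bd B\x Y)\ \cup_{\bd B\x\Pout}\ (B\x\Pout)\, ,
 $$
continuing the collar coordinate $r$ by the interval coordinate of $Y$. Then
$E$ is a manifold without boundary, with a $C^\infty$ foliation of dimension
$m$ and codimension $3$.

Let $\pi_0:E\to\TT^m$ be the continuous map given on the three parts by the
projections onto $\TT^m-\Int B$, $\bd B$ and $B$. To make it smooth, take a
smooth increasing function $\beta$ on $[-1,1]$ with $\beta(r)=r$ for
$|r|\geq\frac12$ and $\beta'(r)>0$ for $r\neq0$, which vanishes to infinite
order at $0$. Let $\hat\beta:\TT^m\to\TT^m$ be $(u,r)\mapsto(u,\beta(r))$ on
the collar and the identity elsewhere. Then
 $$
 \pi=\hat\beta\circ\pi_0:E\to\TT^m
 $$
is smooth. On $\pi^{-1}(\Int B)=\Int B\x\Pout$ we define the \emph{label}
 $$
 a:\pi^{-1}(\Int B)\to A,\qquad a(y,x,b)=\alpha\quad\text{if } b\in U_\alpha\, .
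 $$
It is locally constant.

Finally we define a compact set $K\subset E$. Let
 $$
 Z=\{1,2,\ldots,\infty\}\x\{b\in\Sigma\ ;\ b_1\in A\}\subset P\, .
 $$
This set is compact, $Z\subset\Pin\cup\Pmid$ and $h(Z)\subset\Pmid\cup\Pout$.
Hence $Z\x[0,1]$ has a well defined compact image $K_Y\subset Y$. Let $K$ be
the union of the following three compact sets: the sub-bundle of $E_0$ with
fibre $\RP^1\x(\Sigma\cap U_\#)$, the set $\bd B\x K_Y$, and the set
$B\x\{0\}\x(\Sigma\cap U)$. Note that the $S^2$-coordinate of any point of $K$
lies in the Cantor set $\Sigma$.

\begin{theorem}\label{thm:colourings}
The objects $E$, $\pi$, $a$ and $K$ have the following properties.
\begin{enumerate}
\item[(1)] The image by $d\pi$ of the tangent space to the leaf at $e\in E$ is
$\RR^m$ if $\pi(e)\notin\bd B$, and it is $T_{\pi(e)}\bd B$ if
$\pi(e)\in\bd B$.
\item[(2)] There is a collapse $\theta$ such that, for every colouring
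$\kappa$, there is a diffeomorphism $\lambda$ from $D$ onto an open subset of
a leaf, with $\lambda(D)\subset K$, $\pi\circ\lambda=\theta \bmod\ZZ^m$, and
 $$
 a(\lambda(p))=\kappa(v)\qquad\text{whenever }\ \theta(p)\in v+\Int B\, .
 $$
\end{enumerate}
\end{theorem}

\begin{proof}
On $\pi^{-1}(\bd B)=\bd B\x Y$ the $r$-component of $\pi$ has zero
differential, and its $u$-component is the projection onto $\bd B$. Elsewhere
$\pi$ is a local diffeomorphism on each leaf. This is (1).

The numbers $N_v$, $v\in\NN^m$, are distinct positive integers. So, given
$\kappa$, we can choose $b\in\Sigma$ with
 $$
 b_0=\#,\qquad b_i\in A\ \text{ for } i\geq1,\qquad
 b_{N_v}=\kappa(v)\ \text{ for } v\in\NN^m .
 $$
Let $z_0=(1,b)\in\Pin$. Its stabilizer in $\ZZ^m$ is trivial, so
$y\mapsto[y,z_0]$ is a diffeomorphism of $\RR^m-(\Int B+\ZZ^m)$ onto a leaf of
$E_0$. It sends the sphere $v+\bd B$ to $\bd B\x\{(N_v,b)\}$.

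Let $v\in\NN^m$. The point $h^i(N_v,b)=(N_v-i,g^ib)$ lies in $Z$ for
$0\leq i<N_v$, and in $\Pmid$ for $0<i<N_v$. For $i=N_v$ it is the point
 $$
 z_v'=(0,g^{N_v}b)\in\{0\}\x U_{\kappa(v)}\subset\Pout\, .
 $$
So the leaf of $Y$ that starts at $(N_v,b)$ is a compact interval
$I_v\subset K_Y$, of length $N_v$, which ends at $z_v'$. Distinct $v$ give
distinct, hence disjoint, leaves $I_v$. Therefore the hole $v+\Int B$ is
filled in $E$ by the finger
 $$
 (\bd B\x I_v)\cup(B\x\{z_v'\})\subset K,
 $$
whose tip has label $\kappa(v)$.

Outside the translates of the collar, put $\lambda(p)=[p,z_0]$ if
$p\notin B+\NN^m$, and $\lambda(v+y)=(y,z_v')$ if $y\in B$. The cylinder
$\bd B\x I_v$, together with the two adjacent half collars, is a copy of
$\bd B\x[-1,N_v+1]$. On the translate of the collar by $v$ we put
$\lambda(u,r)=(u,\psi_v(r))$, where $\psi_v:[-1,1]\to[-1,N_v+1]$ is a
diffeomorphism equal to $r$ for $r\leq-\frac12$ and to $r+N_v$ for
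$r\geq\frac12$. Then $\lambda$ is a diffeomorphism of $D$ onto an open subset
of a leaf. The map $\pi\circ\lambda$ lifts to the collapse with
 $$
 \gamma_v(r)=\beta\big(\min(\psi_v(r),0)+\max(\psi_v(r)-N_v,0)\big),
 $$
which does not depend on $\kappa$. We have $\theta(p)\in v+\Int B$ exactly when
$\lambda(p)\in\Int B\x\{z_v'\}$, and this gives (2).
\end{proof}

\begin{remark}
Many leaves of $E$ leave every compact set, through the points omitted in the
definition of $Y$. This does no harm, since we shall work near $K$.
\end{remark}

\section{Realization of $n$-manifolds}\label{sec:manifolds}

Let $n\geq1$, $m=2n+2$ and $Q=(-2,2)^m$. Proposition \ref{prop:tiles} in the
Appendix provides a finite family $\cT$ of properly embedded $n$-dimensional
submanifolds of $Q$, possibly empty, which we call \emph{tiles}. We say that a
properly embedded $n$-dimensional submanifold $L\subset\RR^m$ is \emph{tiled}
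if
 $$
 L\subset(2,\infty)^m\qquad\text{and}\qquad
 (L-v)\cap Q\in\cT\quad\text{for all } v\in\ZZ^m,
 $$
where $L-v$ denotes the translate. The proposition says that every
$n$-manifold is diffeomorphic to a tiled one. We first place $n+1$ lattices of
balls in general position with respect to the tiles.

\begin{lemma}\label{lem:position}
There are smoothly embedded closed balls $B'\subset\Int B$,
$B\subset(0,1)^m$, and vectors $c_0,\ldots,c_n\in(0,1)^m$, such that for every
tile $\tau$:
\begin{enumerate}
\item[(a)] Each point of $\tau\cap[0,1]^m$ lies in $c_j+\Int B'+\ZZ^m$ for
some $j$.
\item[(b)] Let $\Gamma_j=c_j+\bd B+\ZZ^m$. For each $y\in\tau$, the natural map
 $$
 T_y\tau\longrightarrow\bigoplus_{j\,:\,y\in\Gamma_j}\RR^m/T_y\Gamma_j
 $$
is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
For any indices $i_0,\ldots,i_n$, the image of $\tau$ under
$y\mapsto(y_{i_0},\ldots,y_{i_n})$ has measure zero in $\RR^{n+1}$. Hence
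almost every $c=(c_0,\ldots,c_n)$ has the following property: for each point
$y$ of each tile there is a $j$ such that $y-c_j$ has no integer coordinate.
Fix such a $c$. The finitely many sets $\tau\cap[0,1]^m$ are compact, so for
some $\eta>0$ they are covered by the sets $c_j+(\eta,1-\eta)^m+\ZZ^m$. Choose
the balls so that $[\eta,1-\eta]^m\subset B'$. Then (a) holds, and by
compactness it still holds after a small change of $c$.

For $J\subset\{0,\ldots,n\}$ consider the map
 $$
 \tau\x(\bd B+\ZZ^m)^J\to(\RR^m)^J,\qquad
 (y,(u_j)_{j\in J})\mapsto(y-u_j)_{j\in J}\, .
 $$
By Sard's theorem, after a small change of $c$ the point $(c_j)_{j\in J}$ is a
regular value for all $\tau$ and $J$. This is (b).
\end{proof}

Apply section \ref{sec:colourings} to this ball $B$ and to $A=\cT$. Foliate
$\TT^m\x E^{n+1}$ by the products of $\TT^m$ with $n+1$ leaves of $E$. This
foliation has codimension $3n+3$. Consider the closed subset
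 $$
 F=\{(y,e_0,\ldots,e_n)\in\TT^m\x E^{n+1}\ ;\ y=c_j+\pi(e_j)\text{ for all } j\}\, .
 $$
Let $\xi=(y,e_0,\ldots,e_n)\in F$, and suppose that $\pi(e_j)\in\Int B$. Then
$y$ has a unique lift $y_j\in c_j+\Int B\subset Q$, and the label $a(e_j)$ is a
tile. We denote by $\tau_j(\xi)$ the germ at $y$ of subset of $\TT^m$ obtained
by projecting the germ of $a(e_j)$ at $y_j$. It is empty if
$y_j\notin a(e_j)$.

We define $X$ as the set of those $\xi\in F$ such that:
\begin{enumerate}
\item[(i)] $\pi(e_j)\in\Int B'$ for some $j$;
\item[(ii)] the germs $\tau_j(\xi)$, for all $j$ with $\pi(e_j)\in B'$, are
equal and non-empty.
\end{enumerate}

\begin{lemma}\label{lem:X}
The set $X$ is cut out transversally in $\TT^m\x E^{n+1}$. Its foliation has
dimension $n$ and codimension $3n+3$.
\end{lemma}

\begin{proof}
Let $\xi\in X$, let $J=\{j\,;\,\pi(e_j)\in B'\}$, and let
$\tau\subset\TT^m$ be a small $n$-dimensional submanifold representing the
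common germ in (ii). Let $\xi'=(y',e_0',\ldots,e_n')\in F$ be close to $\xi$.
Then $\xi'$ satisfies (i). Since $B'$ is closed, $\pi(e'_j)\in B'$ is possible
only for $j\in J$. For these $j$ we have $a(e'_j)=a(e_j)$, so $\tau_j(\xi')$
is the germ of $\tau$ at $y'$. Hence near $\xi$ the set $X$ is defined by the
equations
 \begin{equation}\label{eqn:local}
 y'\in\tau,\qquad c_j+\pi(e'_j)-y'=0\quad(j=0,\ldots,n)\, .
 \end{equation}
Differentiate the last $n+1$ equations at $\xi$. By theorem
\ref{thm:colourings}(1), the variations of the $e_j$ along their leaves span a
subspace of $(\RR^m)^{n+1}$ whose quotient is
$\bigoplus\RR^m/T_{\pi(e_j)}\bd B$, the sum being over the $j$ with
$\pi(e_j)\in\bd B$. By lemma \ref{lem:position}(b), the variations of $y$
along $\tau$ map onto this quotient. So the equations (\ref{eqn:local}) are
independent along the leaves, and they leave $n$ leaf dimensions.
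\end{proof}

\begin{theorem}\label{thm:solenoid}
There is a solenoid $S\subset X$ with empty interior such that every connected
$n$-manifold is diffeomorphic to a leaf of $S$ without holonomy.
\end{theorem}

\begin{proof}
Let $L$ be a connected tiled submanifold. Let $\theta$ and $\lambda$ be given
by theorem \ref{thm:colourings} for the colouring $\kappa(v)=(L-v)\cap Q$.
Define
 $$
 G:L\x D^{n+1}\to(\RR^m)^{n+1},\qquad
 G(p,p_0,\ldots,p_n)=\big(c_j+\theta(p_j)-p\big)_{j=0,\ldots,n}\, ,
 $$
and let $\hat L=G^{-1}(0)$. Since $\theta$ lifts $\pi\circ\lambda$, the
computation in lemma \ref{lem:X} shows that $0$ is a regular value of $G$. So
$\hat L$ is an $n$-manifold.

\medskip

\emph{Step 1: $\hat L$ is diffeomorphic to $L$.} Let
 $$
 M_0=\{(p,p_0,\ldots,p_n)\in L\x(\RR^m)^{n+1}\ ;\
 |c_j+p_j-p|_\infty\leq1\text{ for all } j\}\, .
 $$
As $L\subset(2,\infty)^m$, this is a closed subset of $L\x D^{n+1}$. As $L$ is
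closed in $\RR^m$, each of the coordinates $p,p_0,\ldots,p_n$ is a proper map
$M_0\to\RR^m$. A collapse moves points by less than $1$ in the norm
$|\cdot|_\infty$, so $M_0$ is a neighbourhood of $\hat L$.

Replace each $\gamma_v(r)$ by $(1-t_v)\gamma_v(r)+t_vr$, with $0<t_v<1$. We
get a collapse $\theta'$ which is a diffeomorphism of $D$. Define $G'$ like
$G$, using $\theta'$. Its zero set lies in $M_0$, and it is the graph
 $$
 \{(p,\theta'^{-1}(p-c_0),\ldots,\theta'^{-1}(p-c_n))\ ;\ p\in L\}\cong L\, .
 $$
Each parameter $t_v$ affects $G'|_{M_0}$ only on a compact set, and at most
$n+1$ parameters are involved at any point. So we can take the $t_v$ small
enough for lemma \ref{lem:stability} to apply. Hence $\hat L\cong L$.

\medskip

\emph{Step 2: $\hat L$ is a leaf of $X$.} The map
 $$
 \Lambda:\hat L\to F,\qquad
 \Lambda(p,p_0,\ldots,p_n)=(p\bmod\ZZ^m,\lambda(p_0),\ldots,\lambda(p_n))
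 $$
is an injective immersion into $\TT^m\x E^{n+1}$, tangent to the leaves, with
image in $\TT^m\x K^{n+1}$. Let $\xi=\Lambda(p,p_0,\ldots,p_n)$. It satisfies
(i) by lemma \ref{lem:position}(a). If $\pi(\lambda(p_j))\in\Int B$, then
$p-c_j=\theta(p_j)\in v+\Int B$ for some $v\in\NN^m$, and
 \begin{equation}\label{eqn:label}
 a(\lambda(p_j))=(L-v)\cap Q,\qquad y_j=p-v\, .
 \end{equation}
So $\tau_j(\xi)$ is the projection of the germ of $L$ at $p$, and (ii) holds.
Thus $\Lambda(\hat L)\subset X$. Since $\hat L$ is connected and has dimension
$n$, the map $\Lambda$ is a diffeomorphism onto an open subset of a leaf
$\ell$ of $X$.

Suppose that $\Lambda(\hat L)\neq\ell$. Then there is a path
$\sigma:[0,1]\to\ell$ with $\sigma(t)\in\Lambda(\hat L)$ for $t<1$ and
$\sigma(1)\notin\Lambda(\hat L)$. The $p$-coordinate of
$\Lambda^{-1}\sigma(t)$, $t<1$, is a continuous lift to $\RR^m$ of the
$\TT^m$-component of $\sigma$. This component is defined on all of $[0,1]$, so
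the lift is bounded. As $p:\hat L\to\RR^m$ is proper,
$\Lambda^{-1}\sigma(t)$ has a limit point in $\hat L$ when $t\to1$. Its image
is $\sigma(1)$, a contradiction. So $\Lambda(\hat L)=\ell$.

The holonomy of a loop in $\ell$ is the product of the holonomies of its
projections to the factors $E$. These projections are images by $\lambda$ of
loops in the contractible set $D$. Hence $\ell$ has no holonomy.

\medskip

\emph{Step 3: compactness.} Let $S$ be the closure, in the compact set
$\TT^m\x K^{n+1}$, of the union of the leaves obtained in step 2 from all
connected tiled $L$. We claim that $S\subset X$.

Let $\xi=(y,e_0,\ldots,e_n)$ be the limit of points $\xi^i$ of such leaves.
Then $\xi\in F$. Say that $\xi^i$ lies over the point $p^i$ of the tiled
submanifold $L^i$, and write $p^i=v^i+y^i$ with $v^i\in\ZZ^m$ and
$y^i\in[0,1]^m$. After passing to a subsequence, the tile
$\tau=(L^i-v^i)\cap Q$ does not depend on $i$, and $y^i$ converges to a lift
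$\tilde y$ of $y$. As $\tau$ is closed in $Q$, we have
$\tilde y\in\tau\cap[0,1]^m$. So $\xi$ satisfies (i) by lemma
\ref{lem:position}(a).

Suppose that $\pi(e_j)\in B'$, that is, $\tilde y\in c_j+w+B'$ for some
$w\in\ZZ^m$. For large $i$ we have $y^i\in c_j+w+\Int B$. By
(\ref{eqn:label}), and since the label is locally constant,
 $$
 a(e_j)=(L^i-v^i-w)\cap Q
 $$
for large $i$. The germ of this tile at $y_j=\tilde y-w$ is the translate by
$-w$ of the germ of $\tau$ at $\tilde y$. Therefore $\tau_j(\xi)$ is non-empty
and does not depend on $j$. This is (ii), and the claim follows.

So $S$ is a compact subset of $X$. Being the closure of a union of leaves, it
is a union of leaves. The $S^2$-coordinate of $e_0$ is part of a system of
transversal coordinates on $X$, so it is locally a submersion $X\to S^2$. It
sends $S$ into the Cantor set $\Sigma$, hence $S$ has empty interior.
\end{proof}

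Theorem \ref{thm:main} now follows from proposition \ref{prop:closing},
applied to the solenoid of theorem \ref{thm:solenoid}. The foliation of $W$
has dimension $n$ and codimension $3n+4$.

\begin{remark}
The leaf $\hat L$ is obtained from $L$ by inserting a neck of length $N_v$
along its intersection with each sphere $c_j+v+\bd B$. These lengths are
unbounded, so the construction does not preserve the metric that $L$ inherits
from $\RR^m$. By \cite{AH}, one cannot prescribe the quasi-isometry type in
theorem \ref{thm:main}.
\end{remark}

\begin{remark}
Multiplying $W$ by a torus foliated by points, we get the same conclusion in
every codimension $q\geq3n+4$.
\end{remark}

\appendix

\section{Manifolds made of finitely many tiles}\label{sec:appendix}

The principle that bounded geometry leads to finitely many local models is
well known, and it goes back to Cheeger's finiteness theorem \cite{Ch}. We need
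an embedded version which is adapted to the lattice $\ZZ^m$, and we prove it
directly. The first lemma is an extrinsic analogue of Greene's theorem
\cite{Gr}.

A properly embedded $n$-dimensional submanifold $L\subset\RR^m$ is called
\emph{$\epsilon$-flat} if the following holds for each $x\in L$. In the ball
of radius $1/\epsilon$ about $x$, the set $L$ is the zero set of a smooth map
$G$ to $\RR^{m-n}$ with $\|dG-A\|\leq\epsilon$, for some constant matrix $A$
with orthonormal rows.

\begin{lemma}\label{lem:flat}
Let $m=2n+2$ and $0<\epsilon<1$. Every $n$-manifold $M$ is diffeomorphic to an
$\epsilon$-flat submanifold of $\RR^m$ contained in $(3,\infty)^m$.
\end{lemma}

\begin{proof}
Put $k=2n+1$, $R=1/\epsilon$ and $c=2R(1+2\sqrt k)$, and let $0<\eta<1$. By
Whitney's theorem we may assume that $M$ is properly embedded in the open cube
$(1,2)^k$. Let $\varpi:O\to M$ be the normal retraction of a tubular
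neighbourhood $O\subset(1,2)^k$. We shrink $O$ so that the derivatives of
$\varpi$ are bounded over each compact subset of $M$.

For $p_0\in M$, let $\phi(p)$ be the orthogonal projection of $p-\varpi(p)$ to
the normal space of $M$ at $p_0$, identified isometrically with $\RR^{k-n}$.
The rows of $d\phi(p_0)$ form an orthonormal basis of that normal space.
Choose a continuous function $\delta:M\to(0,\eta)$ such that the ball of radius
$\delta(p_0)$ about $p_0$ lies in $O$, and such that in this ball
$M=\{\phi=0\}$ and $\|d\phi-d\phi(p_0)\|\leq\eta$. Let
$\rho=\sum t_i\,\chi_i\circ\varpi$, where $(\chi_i)$ is a locally finite
partition of unity on $M$ with compact supports. If the $t_i>0$ are small
enough, then
 $$
 c\rho<\delta\ \text{ on } M,\qquad
 |\nabla\rho|\leq\eta\ \text{ and }\ \|\nabla^2\rho\|\leq\eta\ \text{ on } O\, .
 $$
The map $p\mapsto(p,1)/\rho(p)$ embeds $M$ in $(3,\infty)^m$. It is proper as
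a map to $\RR^m$, since $\rho$ tends to $0$ at infinity in $M$. Let $L$ be its
image.

Let $x_0=(p_0,1)/\rho_0\in L$, where $\rho_0=\rho(p_0)$. For
$(\zeta,t)\in\RR^k\x\RR$ within distance $R$ of $x_0$ we have
$t\geq1/(2\rho_0)$, and so $p=\zeta/t$ satisfies
$|p-p_0|\leq c\rho_0<\delta(p_0)$. Put
$s=(|\nabla\rho(p_0)|^2+\rho_0^2)^{1/2}\geq\rho_0$. In this ball $L$ is the
zero set of
 $$
 G(\zeta,t)=\big(t\,\phi(p),\ (t\rho(p)-1)/s\big),
 $$
and
 $$
 dG=\begin{pmatrix} d\phi(p)&\phi(p)\\ d\rho(p)/s&\rho(p)/s\end{pmatrix}
 \begin{pmatrix} I&-p\\0&1\end{pmatrix}.
 $$
At $p_0$ the first factor has orthonormal rows, because $\nabla\rho(p_0)$ is
tangent to $M$. Its four blocks differ from their values at $p_0$ by at most
$\eta$, $2\eta$, $c\eta$ and $c\eta$. The second factor differs from its value
at $p_0$ by at most $\eta$, and both it and its inverse have norm at most
$1+2\sqrt k$. So the singular values of $A_0=dG(x_0)$ are bounded below in
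terms of $k$, and $\|dG-A_0\|\leq C\eta$, where $C$ depends only on $k$ and
$R$. For $\eta$ small, the map $(A_0A_0^*)^{-1/2}G$ shows that $L$ is
$\epsilon$-flat.
\end{proof}

Next we round off the tangent planes of a flat submanifold to a finite set.

\begin{lemma}\label{lem:rounding}
There are $\epsilon>0$ and a finite family of subsets of $Q=(-2,2)^m$,
depending only on $n$ and $m$, with the following property. Every
$\epsilon$-flat $L\subset\RR^m$ is diffeomorphic to a properly embedded
submanifold $L'$, contained in the $1$-neighbourhood of $L$, such that
$(L'-v)\cap Q$ belongs to the family for all $v\in\ZZ^m$.
\end{lemma}

\begin{proof}
Let $d=\sqrt m+1$. Fix a smooth function $\chi\geq0$ supported in $(-1,1)^m$,
with $\sum_{v\in\ZZ^m}\chi(y-v)=1$. The affine $n$-planes that meet the closed
ball of radius $d$ about $0$ form a compact metric space. Fix a finite
$\epsilon$-dense subset $\mathcal P$ of it.

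Let $V=\{v\in\ZZ^m\,;\,\dist(v,L)\leq d\}$. For $v\in V$ choose a point
$x_v\in L$ nearest to $v$. Choose a plane $H_v$ such that $H_v-v$ belongs to
$\mathcal P$ and is $\epsilon$-close to $(x_v-v)+T_{x_v}L$. For an affine
plane $H$, we denote by $\nu_H$ the orthogonal projector onto its normal
space, and by $\zeta_H(y)$ the difference between $y$ and its orthogonal
projection to $H$. On the open set $O$ where $\sum_{v\in V}\chi(y-v)>0$, put
 $$
 w_v(y)=\frac{\chi(y-v)}{\sum_{v'\in V}\chi(y-v')},\qquad
 \zeta=\sum_{v\in V}w_v\,\zeta_{H_v}\, .
 $$
Let $\nu(y)$ be the orthogonal projector onto the sum of the eigenspaces of
$\sum_{v\in V}w_v(y)\nu_{H_v}$ with eigenvalue larger than $\frac12$. We define
 $$
 L'=\{y\in O\ ;\ \nu(y)\zeta(y)=0\}\, .
 $$
The set $(L'-v)\cap Q$ is determined by the following finite data: for each
$u\in\{-2,\ldots,2\}^m$, whether $v+u\in V$, and if so the element
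$H_{v+u}-(v+u)$ of $\mathcal P$. So for fixed $\epsilon$ it belongs to a finite
family.

It remains to compare $L'$ with $L$. We write $o(1)$ for quantities that tend
to $0$ with $\epsilon$, uniformly in $L$ and in the points considered. Let
$x\in L$ and $H=x+T_xL$. By the implicit function theorem, in the ball of
radius $5d$ about $x$ the set $L$ is the graph over $H$ of a map with $C^1$
norm $o(1)$. Hence $H_v$ is $o(1)$-close to $H$ for all $v\in V$ within $3d$
of $x$. It follows that $\nu$ is smooth and
 \begin{equation}\label{eqn:close}
 \nu=\nu_H+o(1),\qquad\zeta=\zeta_H+o(1)
 \end{equation}
at the points of $O$ within $2d$ of $x$. The $1$-neighbourhood of $L$ lies in
$O$, and there $w_v(y)=\chi(y-v)$. So (\ref{eqn:close}) holds in the $C^1$
sense on the unit ball about $x$.

Every point of $O$ is within $2d$ of some $x\in L$. By (\ref{eqn:close}), all
points of $L'$ are therefore at distance $o(1)$ from $L$. In particular $L'$
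is closed in $\RR^m$. On the unit ball about $x$ the equation $\nu\zeta=0$ is
equivalent to $\nu_H\nu\zeta=0$, and $\nu_H\nu\zeta=\zeta_H+o(1)$ in the $C^1$
sense. So in the ball of radius $\frac34$ about $x$, the set $L'$ is also the
graph over $H$ of a smooth map with $C^1$ norm $o(1)$.

For $p\in L$, the plane $p+\operatorname{im}\nu(p)$ thus meets $L'$ at exactly
one point $f(p)$ within distance $\frac12$ of $p$, and it does so
transversally. The map $f:L\to L'$ is smooth, and $|f(p)-p|=o(1)$. In the graph
coordinates over $H$, it is $o(1)$-close to the identity in the $C^1$ sense on
the disc of radius $\frac18$ about $x$. For small $\epsilon$, it therefore
embeds this disc, and the image contains the disc of radius $\frac1{16}$. Two
points of $L$ with the same image are $o(1)$-close, so $f$ is injective. Every
point of $L'$ is $o(1)$-close to some $x\in L$, so $f$ is surjective. Hence
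$f$ is a diffeomorphism.
\end{proof}

Section \ref{sec:manifolds} relies on the combination of the two lemmas.

\begin{proposition}\label{prop:tiles}
Let $n\geq1$, $m=2n+2$ and $Q=(-2,2)^m$. There is a finite family $\cT$ of
properly embedded $n$-dimensional submanifolds of $Q$, the empty one allowed,
with the following property. Every $n$-manifold is diffeomorphic to a properly
embedded submanifold $L\subset\RR^m$ such that $L\subset(2,\infty)^m$ and
$(L-v)\cap Q\in\cT$ for all $v\in\ZZ^m$.
\end{proposition}

\begin{proof}
Take $\epsilon<1$ as in lemma \ref{lem:rounding}. Apply lemma \ref{lem:flat}
and then lemma \ref{lem:rounding} to each $n$-manifold, and let $\cT$ consist
of the sets $(L'-v)\cap Q$ that occur.
\end{proof}

\end{document}
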